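\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper]{geometry}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\Qb}{\overline{\Q}}
\newcommand{\g}{\mathfrak g}
\newcommand{\s}{\mathfrak s}
\newcommand{\cK}{\mathcal K}
\newcommand{\cP}{\mathcal P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cF}{\mathcal F}
\newcommand{\eps}{\varepsilon}
\renewcommand{\le}{\leqslant}
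\renewcommand{\ge}{\geqslant}

\begin{document}

\title{Short free pairs in matrix groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $S$ generate a subgroup of $\GL(d,F)$ that is not solvable-by-finite,
where $F$ has characteristic $0$. We prove that two words of length at most
$C^d$ in $S$ freely generate a free group, with $C$ an absolute constant,
and that the height gap in dimension $d$ is at least $C^{-d}$. Both bounds
become polynomial in $d$ once some short word has an eigenvalue of infinite
order on the semisimple part of the Zariski closure. Babai's diameter
conjecture implies that they are always polynomial.
\end{abstract}

\maketitle

\section{Introduction}

Tits \cite{Tits} proved that a finitely generated linear group which is not
solvable-by-finite contains a \emph{free pair}: two elements that freely
generate a free group. We ask how long these elements must be as words in
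given generators.

Breuillard, Eick, Hofmann, Holt and O'Brien \cite{BEHHO} made the argument
of Tits quantitative. For bi-proximal $x,y$ in general position, their
Theorem 3.5 gives an $n$ such that $x^n,y^n$ is a free pair. This $n$ depends
on norms, eigenvalue gaps and distances between eigenspaces, and suitable
$x,y$ are shown to exist under extra hypotheses on the group. Earlier,
Breuillard \cite{Bre08} had shown that some length $N(d)$, depending only on
the dimension, always suffices. His proof rests on the height gap theorem
\cite{Bre11}. The height gap constants are effective (see \cite{BB}), but we
know of no stated bound for them, or for $N(d)$, in terms of $d$. Chen,
Hurtado and Lee \cite{CHL} gave a second proof of the height gap, using
words for which they indicate a doubly exponential length. They record
Breuillard's question of whether the gap is at least $d^{-O(1)}$.

We give bounds that do not depend on the matrix entries and need no extra
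hypothesis. Let $F$ have characteristic $0$, let $S\subset\GL(d,F)$ be finite
and symmetric with $1\in S$, and let $\Gamma=\langle S\rangle$. Let $\s$ be
the Lie algebra of the Zariski closure of $\Gamma$, modulo its solvable
radical. Then $\s\ne0$ exactly when $\Gamma$ is not solvable-by-finite.
Call $g\in\Gamma$ \emph{non-cyclotomic} if one of its eigenvalues on $\s$ is
not a root of unity, and let $\tau(S)$ be the least length of such an
element. The normalized height $\hat h(S)$ is recalled in
Section~\ref{sec:heights}.

\begin{theorem}\label{main}
There is an absolute constant $C$ such that the following hold whenever
$\Gamma$ is not solvable-by-finite.
\begin{enumerate}[\rm(a)]
\item $S^N$ contains a free pair for some $N\le d^C\tau(S)$.
\item If $F=\Qb$, then $\hat h(S)\ge 1/(d^C\tau(S))$.
\item $\tau(S)\le 12d\cdot2^{8d+6}$.
\end{enumerate}
\end{theorem}

\medskip\noindent
{\bf Arbitrary linear groups.}
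By (c), in characteristic $0$ we have $N(d)\le 2^{O(d)}$, and the height gap
is at least $2^{-O(d)}$. Part (c) is an effective form of Schur's theorem on
linear torsion groups; uniform versions without an explicit bound appear in
\cite{Bre11,Whang}.

\medskip\noindent
{\bf Groups with a proximal element, and $p$-adic groups.}
The following covers, in characteristic $0$, the two settings in which the
methods of \cite[Theorems 8.1 and 8.2]{BEHHO} are shown to terminate.

\begin{corollary}\label{cor}
\begin{enumerate}[\rm(a)]
\item Let $\Gamma\le\GL(d,\C)$ be strongly irreducible. Suppose some
$g\in S^t$ has two eigenvalues whose ratio is not a root of unity; for
example, $d\ge2$ and $g$ is proximal. Then $S^N$ contains a free pair for
some $N\le td^C$.
\item Suppose some element of $\Gamma$, of any length, has an eigenvalue on
$\s$ that is not an algebraic integer; for example, $\Gamma$ is unbounded and
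Zariski-dense in $\SL(d)$ over a $p$-adic field. Then $S^N$ contains a free
pair for some $N\le d^{C+4}$.
\end{enumerate}
\end{corollary}

\medskip\noindent
{\bf Polynomial bounds in general.}
Babai's conjecture predicts that every connected Cayley graph of a
non-abelian finite simple group $X$ has diameter $(\log|X|)^{O(1)}$. It is
open in unbounded rank; see \cite{EMST}.

\begin{theorem}\label{babai}
The bound $\tau(S)\le d^{O(1)}$ holds for all $S$ as in Theorem~\ref{main}
if and only if Breuillard's question has a positive answer. Both follow from
Babai's conjecture for groups of Lie type, and both imply
$N(d)\le d^{O(1)}$ in characteristic $0$.
\end{theorem}

Section~\ref{sec:prelim} sets up norms and heights.
Section~\ref{sec:schur} finds a non-cyclotomic element, and
Section~\ref{sec:gap} derives a height gap from it.
Section~\ref{sec:escape} shows that short words escape from hypersurfaces.
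Section~\ref{sec:cartan} makes this escape quantitative at one place and
builds the free pair. The last two sections assemble the results. The overall
plan, and the choice of a place by averaging, come from \cite{Bre08,BB}.
Other borrowed ideas are credited where they are used.

We do not prove a polynomial bound unconditionally, and the lower bound for
$N(d)$ in Section~\ref{sec:comments} is only linear. We do not treat positive
characteristic, and our exponents are too large for practical computation.

\section{Preliminaries and notation}\label{sec:prelim}

Generating sets are always finite and symmetric and contain $1$. Matrices act
on column vectors, and constants implied by $O(\cdot)$ are absolute. If the
image of $\langle S\rangle$ in a representation spans a space of dimension at
most $n$, then $S^n$ already spans it, because the spans of the $S^j$
increase strictly until they stabilize. We call this the \emph{spanning
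principle}.

\subsection{Reduction to a simple group}

The entries of $S$ generate a field that embeds in $\C$, so we take
$F\subset\C$. Let $\g$ be a simple ideal of $\s$, of dimension $m\le d^2$,
and let $G=\Aut(\g)^0$. There are at most $d$ simple ideals, and
$\Aut(\g)/G$ has order dividing $6$. So the elements of $\Gamma$ that
preserve $\g$ and act on it through $G$ form a subgroup $\Gamma_\g$ of index
at most $6d$. This subgroup is generated by $\Gamma_\g\cap S^{12d}$, and its
image in $G$ is Zariski-dense. Write $S_{\g,t}$ for the image of
$\Gamma_\g\cap S^{12dt}$ in $G$.

If $g$ is non-cyclotomic, then some $g^j$ with $j\le d$ preserves a simple
ideal $\g$ and has an eigenvalue of infinite order on it, and
$g^{6j}\in\Gamma_\g$. Hence:
\begin{equation}\label{reduce}
\text{for some $\g$, the set $S_{\g,\tau(S)}$ contains a non-cyclotomic
element.}
\end{equation}

From now on $G\le\GL(\g)$ is an adjoint simple group of dimension $m\ge3$. We
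call $S\subset G$ \emph{dense} if it generates a Zariski-dense subgroup. Fix
a Chevalley basis of $\g$. Then $G$ is a smooth group scheme over $\Z$ with
geometrically connected fibres and a split maximal torus $T$.

\begin{lemma}\label{special}
Let $S\subset G(\C)$ be dense and let $g\in\langle S\rangle$ be
non-cyclotomic. Some specialization of the matrix entries maps $S$ to a dense
subset of $G(\Qb)$ and keeps $g$ non-cyclotomic.
\end{lemma}

\begin{proof}
Let $z$ be an eigenvalue of $g$ of infinite order. Let $\Delta\ne0$ be the
determinant of the coordinates of $m^2$ elements of $\langle S\rangle$ that
span $\End(\g)$. Let $R$ be the $\Qb$-algebra generated by the entries of
$S$, $z^{\pm1}$ and $\Delta^{-1}$. Some homomorphism $R\to\Qb$ sends $z$ to
an element of infinite order: if $z$ is transcendental, then all but finitely
many values occur. The specialized group is infinite and irreducible on $\g$,
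so its Zariski closure has Lie algebra $\g$.
\end{proof}

Free pairs and non-cyclotomic elements lift through both reductions.

\subsection{Norms}

Let $k$ be $\C$ or a finite extension of $\Q_p$. In the first case, let $\cK$
be the standard maximal compact subgroup of $G(k)$, and give $\g$ the
$\cK$-invariant Hermitian norm defined by the Killing form. The Chevalley
basis and its dual then have norms at most $m^{O(1)}$. In the second case,
let $\cK=G(\cO_k)$ and use the maximum norm in the Chevalley basis. In both
cases $\|\ad X\|\le\|X\|$, and the Iwasawa and Cartan decompositions hold.
The latter reads $g=\kappa_1t\kappa_2$, with $\kappa_i\in\cK$, $t\in T(k)$
and $|\alpha(t)|\ge1$ for all positive roots $\alpha$. We have
$\|g\|=\|g^{-1}\|=\max_\alpha|\alpha(t)|$, and we put
$\|S\|=\max_{s\in S}\|s\|$.

Let $\cP_D$ be the space of functions on $G$ given by polynomials of degree
at most $D$ in the matrix entries. It is stable under translations. It is
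also stable under inversion, because $G$ preserves the Killing form. Let
$\|P\|$ be the supremum of $|P|$ on $\cK$ if $k=\C$, and on
$G(\cO_{\bar k})$ otherwise.

\begin{lemma}\label{poly}
If $P,Q\in\cP_D$ and $g\in G(k)$, then
\[
|P(g)|\le(D+1)^m\|P\|\,\|g\|^D
\quad\text{and}\quad
\|PQ\|\ge2^{-24mD}\|P\|\,\|Q\|.
\]
\end{lemma}

\begin{proof}
The function $t\mapsto P(\kappa_1t\kappa_2)$ is a combination of at most
$(D+1)^m$ characters, each a sum of at most $D$ roots, with coefficients of
modulus at most $\|P\|$. This gives the first inequality.

If $k\ne\C$, then the norm is multiplicative, since the special fibre of $G$
is smooth and geometrically connected. If $k=\C$, then some coset of a
maximal torus of $\cK$ contains a maximum point of $|P|$ and one of $|Q|$. On
this coset $P$ and $Q$ are Laurent polynomials in at most $m$ simple roots,
with exponents in $[-6D,6D]$. The Mahler measure of such a polynomial lies
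between $2^{-12mD}$ times its supremum and its supremum, and the Mahler
measure is multiplicative.
\end{proof}

\subsection{Heights}\label{sec:heights}

For a function $\theta$ on the places of a number field $K$, write
$\int\theta=[K:\Q]^{-1}\sum_v[K_v:\Q_v]\,\theta_v$. Put $\iota_v=1$ if $v$
is archimedean and $\iota_v=0$ otherwise. Then $\int\iota=1$, and
$\int\log|z|_v=0$ for $z\in K^\times$. For $S\subset\GL(d,K)$, the
\emph{normalized height} is $\hat h(S)=\int\log R_v(S)$, where
$R_v(S)=\lim_n\|S^n\|_v^{1/n}$. For $S\subset G(K)$, put
\[
e_v=e_v(S)=\inf_{x\in G(\overline{K_v})}\log\|xSx^{-1}\|_v,
\qquad e(S)=\int e_v .
\]
Neither height changes when $K$ is enlarged, and $\hat h(S)\le e(S)$. The
next lemma is a form of an inequality in \cite{Bre11,BF}.

\begin{lemma}\label{diffuse}
$e_v(S^n)\ge\frac12\sqrt{n/m}\;e_v(S)$.
\end{lemma}

\begin{proof}
Replace $S$ by an arbitrary conjugate, defined over $k$. The group $G(k)$
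acts on its symmetric space or Bruhat--Tits building. This is a complete
CAT(0) space with a point $o$ fixed by $\cK$, and we scale it so that
$\log\|g\|\le\dist(o,go)\le\sqrt m\log\|g\|$.

Let $c_j$ and $r_j$ be the circumcentre and circumradius of $S^jo$. Every
point $y$ satisfies
$\max_{z\in S^jo}\dist(y,z)^2\ge r_j^2+\dist(y,c_j)^2$. For $s\in S$ we have
$S^jo\subset sS^{j+1}o$, so $\dist(sc_{j+1},c_j)^2\le r_{j+1}^2-r_j^2$. For
some $j<n$ the right side is at most $r_n^2/n$. Every $s\in S$ then moves
$c_{j+1}$ by at most $2r_n/\sqrt n\le2\sqrt{m/n}\log\|S^n\|$. Finally,
$c_{j+1}$ lies in $G(k)o$ if $k=\C$. Otherwise it is as close to $G(k)o$ as
we wish, provided $k$ is chosen sufficiently ramified.
\end{proof}

\begin{lemma}\label{place}
Suppose $e(S)\ge1$ and $Q\ge1$. Let $\theta$ be finitely supported, with
$\int\theta=0$ and $\theta_v\le Q(\iota_v+e_v)$ for all $v$. Then some place
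satisfies $e_v>0$ and $\iota_v+|\theta_v|\le5Qe_v$.
\end{lemma}

\begin{proof}
We have $\int(\iota+|\theta|)\le1+2Q(1+e(S))\le5Qe(S)$.
\end{proof}

We apply this only with $Q=m^{O(1)}$, and we then say that $v$ is
\emph{adapted} to $\theta$. At an adapted place we use the following
conventions. We conjugate $S$ in $G(k)$, for a finite extension $k$ of $K_v$
that we enlarge as needed, so that $\log\|S\|\le2e_v$. If $v$ is finite, we
raise the absolute value to a power so that $e_v=1$. Thus $e_v\ge m^{-O(1)}$
in all cases.

Put $\Theta=\exp(e_v)$. A quantity is \emph{moderate} if it is at most
$\Theta^{m^{O(1)}}$, and $X\lesssim Y$ means that $X$ is at most a moderate
multiple of $Y$. Real numbers up to $\exp(m^{O(1)})$ are moderate. So are
$\exp|\theta_v|$ and the norms of words of length $m^{O(1)}$.

\subsection{The Ping-Pong Lemma}

We use the following linear form of the lemma of Tits. Here $u\otimes f$ is
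the map $w\mapsto f(w)u$.

\begin{lemma}\label{pingpong}
Let $x,y$ be automorphisms of a normed $k$-space, and let $0<\delta\le1$ and
$0<\eps\le\delta^2/8$. Suppose that each letter $a\in\{x^{\pm1},y^{\pm1}\}$
has the form $c_a(u_a\otimes f_a+r_a)$, where
\[
\|u_a\|=\|f_a\|=1,\qquad\|r_a\|\le\eps,\qquad|c_a|\ge1/\eps .
\]
If $|f_a(u_b)|\ge\delta$ whenever $b\ne a^{-1}$, then $x,y$ is a free pair.
\end{lemma}

\begin{proof}
Let $b\ne a^{-1}$ and $\|w\|\le\delta/2$. Then $a(u_b+w)=c(u_a+w')$, where
$c=c_af_a(u_b+w)$. We have $|c|\ge\delta/(2\eps)\ge4$ and
$\|w'\|\le3\eps/\delta\le\delta/2$. By induction, a non-trivial reduced word
with rightmost letter $b$ sends $u_b$ to a vector of norm at least $2$.
\end{proof}

\section{Existence of non-cyclotomic elements}\label{sec:schur}

\begin{theorem}\label{schur}
Let $\tilde G\le\SL(V)$ be a connected almost simple complex group acting
irreducibly on $V=\C^n$. Let $S$ generate a Zariski-dense subgroup $\Gamma$
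of $\tilde G$, and put $L=2^{8n+6}$. Then some element of $S^L$ has an
eigenvalue that is not a root of unity.
\end{theorem}

Fix a prime $q$ with $n+1<q<2n+2$.

\begin{lemma}\label{extend}
Let $\sigma\in\Aut(\C)$ and $j\in\{1,q\}$. If $\tr(g^q)=\sigma(\tr(g^j))$ for
all $g\in S^L$, then the same holds for all $g\in\Gamma$.
\end{lemma}

\begin{proof}
By Newton's identities, $\tr(g^q)=\sum_{i=1}^n(-1)^{i-1}i\,\tr(g\,|\,U_i)$,
where $U_i=\Lambda^iV\otimes\mathrm{Sym}^{q-i}V$. The sum of the $U_i$ has
dimension at most $2^n2^{q+n}\le2^{4n+2}$. So the difference of the two sides
is a linear function on a representation of $\Gamma$ of degree at most
$2^{4n+3}$. Apply the spanning principle.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{schur}]
Suppose that all eigenvalues of elements of $S^L$ are roots of unity. Let
$q^a$ be the largest power of $q$ that divides the order of one of them.

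Suppose first that $a\ge1$. Let $\Sigma\le\Aut(\C)$ be the group that fixes
all roots of unity whose order is not divisible by $q^a$, and let
$\sigma\in\Sigma$. Then $\tr(g^q)=\sigma(\tr(g^q))$ on $S^L$, and hence on
$\Gamma$. Let $H$ be the identity component of the Zariski closure of
$\{(g,\sigma(g)):g\in\Gamma\}$. The $q$th power map of $H$ is dominant, so
$\tr h_1=\tr h_2$ for all $(h_1,h_2)\in H$. Both projections of $H$ are
irreducible, so there is $c\in\GL(V)$ with $h_2=ch_1c^{-1}$ on $H$.

Since $(g,\sigma(g))$ normalizes $H$, Schur's lemma gives
$\sigma(g)=\epsilon(g)cgc^{-1}$ for a character $\epsilon$ of $\Gamma$.
Taking determinants, $\epsilon^n=1$. Each coset of $\ker\epsilon$ is
Zariski-dense in $\tilde G$, so it contains some $g$ with $\tr(g^q)\ne0$.
Hence $\epsilon^q=1$, and so $\epsilon=1$. Thus $\Sigma$ preserves the
spectrum of every $g\in\Gamma$. But a root of unity of order divisible by
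$q^a$ has at least $q-1>n$ images under $\Sigma$, a contradiction.

So $a=0$. Choose $\sigma$ that raises each root of unity of order prime to
$q$ to its $q$th power. Then $\tr(g^q)=\sigma(\tr g)$ on $S^L$, and hence on
$\Gamma$. If $V$ has highest weight $\lambda$, then the left side is a
virtual character of $\tilde G$ in which the irreducible module $V(q\lambda)$
occurs once. The right side is an irreducible character of $\Gamma$ of degree
$n$. Distinct irreducible $\tilde G$-modules remain distinct and irreducible
over $\Gamma$, so linear independence of characters gives
$\dim V(q\lambda)=n$. This contradicts Weyl's dimension formula.
\end{proof}

\section{The height gap}\label{sec:gap}

\subsection{The bound}
Put $\ell=m^5$ and $M_0=\operatorname{lcm}(1,\ldots,\ell)$.

\begin{theorem}\label{gap}
Let $S\subset G(\Qb)$ be dense. If some $g\in S$ has an eigenvalue $\mu$ with
$\mu^{M_0}\ne1$, then $e(S)\ge cm^{-13}$ for an absolute constant $c>0$.
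\end{theorem}

The idea is that, if $e(S)$ is small, then a spectral projector of $g$ is
nearly integral and nearly orthogonal. The commutator of two orthogonal
projectors has norm at most $1/2$, and this will violate the product formula.

\subsection{Spectral projectors}
The first lemma is a Vandermonde estimate in the spirit of \cite{MiWa}.

\begin{lemma}\label{vander}
Let $z\in K^\times$ satisfy $z^j\ne1$ for $1\le j<\ell$, and put
$\psi_v(z)=\log^+\bigl(\ell^{-\iota_v}|1-z|_v^{-1}\bigr)$. Then
\[
\int\psi_v(z)\le\frac{\log\ell}{\ell-1}+\ell\int\log^+|z|_v .
\]
\end{lemma}

\begin{proof}
Let $\Delta=\det(z^{ij})_{0\le i,j<\ell}=\prod_{i<j}(z^j-z^i)$, which is
non-zero, and let $n=\binom\ell2$. Each factor has modulus at most
$\ell^{\iota_v}|1-z|_v\max(1,|z|_v)^\ell$. Use this bound when $\psi_v(z)>0$,
and Hadamard's inequality otherwise. In both cases
\[
\log|\Delta|_v\le-n\psi_v(z)+\tfrac12\iota_v\ell\log\ell+n\ell\log^+|z|_v .
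\]
Now integrate.
\end{proof}

\begin{lemma}\label{projector}
Let $g\in G(k)$ with $\log\|g\|\le\eps$. Partition the distinct eigenvalues
of $g$ into two non-empty sets at distance $\delta$, and let $\pi$ be the
spectral projector for the first set. Then
\[
\|2\pi-1\|\le\bigl(1+6\exp(\eps)\sqrt{m\eps}/\delta\bigr)^m
\ \text{ if $k=\C$},\qquad
\|\pi\|\le\max\bigl(1,\exp(\eps)/\delta\bigr)^m\ \text{ otherwise}.
\]
\end{lemma}

\begin{proof}
After an isometric change of basis, $g$ is upper triangular and
\[
g=\begin{pmatrix}D_1+N_1&Y\\0&D_2+N_2\end{pmatrix},\qquad
\pi=\begin{pmatrix}1&X\\0&0\end{pmatrix},
\]
with $D_i$ diagonal and $N_i$ strictly upper triangular. Define
$\mathcal DX=D_1X-XD_2$ and $\mathcal NX=N_1X-XN_2$. Since $g$ commutes with
$\pi$, we have $(\mathcal D+\mathcal N)X=Y$. The map $\mathcal N$ moves
entries away from the diagonal, so
\[
X=\sum_{j=0}^{m-2}(-\mathcal D^{-1}\mathcal N)^j\mathcal D^{-1}Y,
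\qquad\|\mathcal D^{-1}\|\le1/\delta .
\]
This proves the non-archimedean bound.

For $k=\C$, let $\nu$ be the Hilbert--Schmidt norm of the strictly upper
triangular part of $g$. Since $\det g=1$, the squared moduli of the
eigenvalues sum to at least $m$. Hence
$\nu^2\le m(\exp(2\eps)-1)\le2m\eps\exp(2\eps)$. Also
$\|X\|\le\sum_{j=1}^{m-1}(2\nu/\delta)^j$, so
$\|2\pi-1\|\le1+2\|X\|\le(1+4\nu/\delta)^m$.
\end{proof}

\subsection{The proof of Theorem \ref{gap}}

\begin{proof}
Let $\pi$ be the spectral projector of $g$ for the eigenvalues $\lambda$ with
$\lambda^{M_0}=1$. Since $1$ is an eigenvalue, $\pi\ne0,1$.

We claim that $\xi=[\pi,h\pi h^{-1}]$ is non-zero for some $h\in S^{m^2}$.
The conjugates $h\pi h^{-1}$ with $h\in S^{m^2}$ span the same space as all
$G$-conjugates of $\pi$. So if the claim fails, these conjugates are
commuting idempotents, and there are only finitely many of them. Then $\pi$
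commutes with the connected group $G$, contrary to irreducibility. This
proves the claim. As $S^{m^2}$ spans $\End(\g)$, some $h'\in S^{m^2}$ has
$\tr(\xi h')\ne0$. So $\xi h'$ has an eigenvalue $\zeta\ne0$.

Let $K$ contain $\zeta$, the entries of $S$ and the eigenvalues of $g$. At
each place replace $S$ by a conjugate, and put $\eps_v=\log\|S\|_v$. We can
make $\eps=\int\eps_v$ as close to $e(S)$ as we wish. Let $w_v$ be
$\log\|2\pi-1\|_v$ at archimedean places and $\log\|\pi\|_v$ elsewhere. Since
$\xi=\frac14[2\pi-1,h(2\pi-1)h^{-1}]$, we have
\[
\log|\zeta|_v\le-\iota_v\log2+2w_v+3m^2\eps_v .
\]

Let $z$ run over the ratios $\mu/\lambda$ of eigenvalues of $g$ with
$\lambda^{M_0}=1\ne\mu^{M_0}$. There are at most $m^2/4$ of them. Each
satisfies the hypothesis of Lemma~\ref{vander}, and
$\int\log^+|z|_v\le\eps$. As $|\lambda-\mu|_v=|1-z|_v$,
Lemma~\ref{projector} gives
\[
w_v\le m\Bigl(\sum_z\psi_v(z)+\eps_v+6\ell\iota_v\sqrt{m\eps_v}\Bigr).
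\]
By the product formula, Lemma~\ref{vander} and Cauchy--Schwarz,
\[
\log2\le\frac{m^3\log\ell}{2(\ell-1)}
+O\bigl(m^8\eps+m^{13/2}\sqrt\eps\bigr).
\]
The first term on the right is below $0.31$ for $m\ge3$, so
$\eps\ge cm^{-13}$.
\end{proof}

By Lemma~\ref{diffuse}, the conclusion of Theorem~\ref{gap} gives
$e(S^n)\ge1$ for some $n=m^{O(1)}$. We can then pass to the normalized
height.

\begin{lemma}\label{hhat}
If $S\subset G(\Qb)$ is dense and $e(S)\ge1$, then $\hat h(S)\ge m^{-O(1)}$.
\end{lemma}

\begin{proof}
Let $B\subset S^{m^2}$ be a basis of $\End(\g)$, and let
$\Delta=\det(\tr(bb'))_{b,b'\in B}\ne0$. By Cramer's rule, the coordinates of
$g\in S^n$ in this basis are determined by the traces $\tr(gb)$, and these
have modulus at most $m^{\iota_v}R_v(S)^{n+m^2}$. Traces are invariant under
conjugation, so
\[
e_v(S^n)\le m^{O(1)}(\iota_v+e_v(S))-\log|\Delta|_v+(n+m^2)\log R_v(S).
\]
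Integrating and using Lemma~\ref{diffuse}, we obtain
$\bigl(\frac12\sqrt{n/m}-m^{O(1)}\bigr)e(S)\le(n+m^2)\hat h(S)$. Take $n$ to
be a large enough power of $m$.
\end{proof}

\section{Escape from hypersurfaces}\label{sec:escape}

\subsection{The bound}
In this section and the next, $S\subset G(\Qb)$ is dense and $e(S)\ge1$.

\begin{theorem}\label{escape}
\begin{enumerate}[\rm(a)]
\item Let $H$ be a proper closed subgroup of $G$ defined over $\Qb$. Every
finite set $\cF\subset(G/H)(\Qb)$ satisfies
$|S\cF|\ge(1+m^{-O(1)})|\cF|$.
\item Let $D\ge2$. For some $N\le m^{O(1)}\log D$, no non-zero $P\in\cP_D$
with coefficients in $\Qb$ vanishes on $S^N$.
\end{enumerate}
\end{theorem}

Becker and Breuillard \cite[Theorem 1.1 and Corollary 1.5]{BB} prove such
statements with constants depending on $m$. What we need is the polynomial
dependence. Our proof of (a) is a finite version of Furstenberg's argument
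with invariant measures.

\subsection{Almost invariant subspaces}
Let $\mathfrak{so}(\g)\cong\Lambda^2\g$ be the space of operators that are
skew for the Killing form. By a theorem of Kostant \cite{Kos}, the adjoint
module occurs in it exactly once. So
$\mathfrak{so}(\g)=\ad\g\oplus\mathfrak c$, where the $G$-module
$\mathfrak c$ has no constituent isomorphic to $\g$. It follows that
$\mathfrak c$ is orthogonal to $\ad\g$ for the trace form.

\begin{lemma}\label{burnside}
There are an adapted place $v$ and a set $B\subset S^{m^4}$ of size at most
$m^4$ with the following properties.
\begin{enumerate}[\rm(i)]
\item For each $\phi\in\End(\g_k)$ there are $c_b\in k$, with
$|c_b|\lesssim\max_{b'\in B}|\tr(\phi b')|$, such that the map
$Z\mapsto\sum_{b\in B}c_b\,bZb^{-1}$ kills $\mathfrak c$ and sends $\ad X$ to
$\ad\phi(X)$.
\item Each $\phi$ of norm at most $1$ is a combination, with moderate
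coefficients, of $m^2$ products of at most $m^2$ operators $\ad X$, with $X$
in the Chevalley basis.
\item The integers $1,\ldots,12m$ have modulus $\gtrsim1$.
\item Some $a\in S^{m^{O(1)}}$ has an eigenvalue of modulus at least
$\Theta^{4m}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\mathcal E$ be the algebra spanned by $\langle S\rangle$ acting on
$\mathfrak{so}(\g)$, and let $B\subset S^{m^4}$ give a basis of it. Since
$\mathcal E$ is semisimple, the Gram determinant $\Delta_1$ of $B$ for the
trace form on $\mathfrak{so}(\g)$ is non-zero. By Burnside's theorem, $m^2$
products as in (ii) form a basis of $\End(\g)$. Let $\Delta_2\in\Z$ be the
determinant of their coordinates.

At every place, each of $\Delta_1$, $\Delta_2$ and $(12m)!$ has modulus at
most $\exp(m^{O(1)}(\iota_v+e_v))$. Choose $v$ adapted to
$\log|\Delta_1\Delta_2(12m)!|_v$. Then all three have modulus $\gtrsim1$.
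This gives (iii), and Cramer's rule gives (ii). By density and Kostant's
theorem, $\mathcal E\otimes k$ contains the map described in (i). Its trace
against $b$ is $\tr(\phi b)$, so Cramer's rule gives (i).

Restricting to $\ad\g$, we see that $\|\phi\|\lesssim\max_b|\tr(\phi b)|$.
Lemma~\ref{diffuse} provides $g\in S^n$ with
$\|g\|\ge\Theta^{\sqrt{n/m}/2}$. Hence some $gb$ has an eigenvalue of modulus
$\gtrsim\|g\|$, and (iv) follows for a suitable $n=m^{O(1)}$.
\end{proof}

Fix $v$, $B$ and $a$. The spectrum of $a$ contains $1$ and is closed under
inversion. By (iv), there is $\omega\ge\Theta^2$ such that no eigenvalue has
modulus strictly between $\omega\Theta^{-2}$ and $\omega\Theta^2$, and some
eigenvalue has modulus above $\omega$. Let $\pi$ and $\pi^*$ be the spectral
projectors of $a$ and of $a^{-1}$, respectively, for their eigenvalues of
modulus above $\omega$. They are adjoint for the Killing form. Put
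$\pi'=1-\pi$.

On the circles $|z|=\omega\Theta^{\pm1}$ we have
$|\det(z-a)|\ge(1-\Theta^{-1})^m$, so the resolvent has moderate norm there.
Its Laurent expansion on these circles is
\[
(z-a)^{-1}=\sum_{j\ge0}a^j\pi'z^{-j-1}-\sum_{j\ge0}a^{-j-1}\pi z^j .
\]
Cauchy's estimates, which also hold over non-archimedean fields, give
\begin{equation}\label{cauchy}
\|a^j\pi'\|\lesssim(\omega/\Theta)^j,\qquad
\|a^{-j}\pi\|\lesssim(\omega\Theta)^{-j}\qquad(j\ge0),
\end{equation}
uniformly in $j$. The same holds for $a^{-1}$ and $\pi^*$.

For a subspace $W\le\g_k$, define the seminorm
\[
\|\phi\|_W=\sup\{\dist(\phi w,W):w\in W,\ \|w\|\le1\},
\]
where $\dist$ is the distance given by the norm. It satisfies
\begin{equation}\label{leibniz}
\|\phi_1\phi_2\|_W\le\|\phi_1\|\,\|\phi_2\|_W+2\|\phi_1\|_W\|\phi_2\|.
\end{equation}

\begin{lemma}\label{split}
Let $W$ be a random subspace of $\g_k$ that takes finitely many values.
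Suppose that, for each $s\in S$, the laws of $W$ and $sW$ differ by at most
$\eta$ in total variation. Let $A\ge1$. With probability at least
$1-m^{O(1)}A\eta$, both $\|\pi\|_W$ and $\|\pi^*\|_W$ are
$\lesssim\Theta^{-A}$. The implied constants do not depend on $A$.
\end{lemma}

\begin{proof}
By symmetry it suffices to treat $\pi$. Each $W$ has a basis $(w_i)$ that is
orthogonal for both seminorms $\|\pi w\|$ and $\|\pi'w\|$. (Take $w_1$
maximizing $\|\pi'w\|/\|\pi w\|$, pass to an orthogonal complement for the
second seminorm, and use induction.) Let $n_t(W)$ be the number of $i$ with
$\|\pi w_i\|>t\|\pi'w_i\|$. This is the largest dimension of a subspace of
$W$ whose non-zero vectors all satisfy that inequality.

Put $\delta=\Theta^{-A}$. By \eqref{cauchy}, applying $a^j$ multiplies
$\|\pi w\|/\|\pi'w\|$ by a factor $\gtrsim\Theta^{2j}$. So
$n_{1/\delta}(a^jW)\ge n_\delta(W)$ for some $j\le A+m^{O(1)}$ that does not
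depend on $W$. Therefore
\[
\mathbb E\bigl(n_\delta(W)-n_{1/\delta}(W)\bigr)
\le\mathbb E\,n_{1/\delta}(a^jW)-\mathbb E\,n_{1/\delta}(W)
\le m^{O(1)}A\eta .
\]
Hence $n_\delta(W)=n_{1/\delta}(W)$ with the stated probability.

When this equality holds, write $w\in W$ as $w^++w^-$, where $w^+$ involves
the $w_i$ counted by $n_{1/\delta}$ and $w^-$ involves the others. Then
$\pi w-w^+=\pi w^--\pi'w^+$ has norm at most
$\delta(\|\pi'w\|+\|\pi w\|)\lesssim\delta\|w\|$.
\end{proof}

\begin{lemma}\label{component}
Write $Z=\pi-\pi^*$ as $\ad Y+Z'$ with $Z'\in\mathfrak c$. Then
$\|Y\|\gtrsim1$.
\end{lemma}

\begin{proof}
Take a maximal torus containing the semisimple part $a_s$ of $a$. Let $\chi$
be the sum of the roots $\alpha$ with $|\alpha(a_s)|>\omega$, so that
$\chi\ne0$. The Killing form satisfies $\langle Y,X\rangle=\tr(Z\ad X)$. This
is $0$ when $X$ is a root vector, and is $2\chi(X)$ when $X$ lies in the
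Cartan subalgebra. So $Y$ lies in the Cartan subalgebra, and for a root
$\beta$ with coroot $h_\beta$,
\[
\beta(Y)=4\chi(h_\beta)/\langle h_\beta,h_\beta\rangle .
\]
For some $\beta$, this is a ratio of two non-zero integers in $[-12m,12m]$.
Since $|\beta(Y)|\le\|\ad Y\|\le\|Y\|$, the result follows from
Lemma~\ref{burnside}(iii).
\end{proof}

\subsection{The proof of Theorem \ref{escape}}

\begin{proof}
(a) Suppose that $|S\cF|<(1+\eta)|\cF|$. If $\dim H>0$, let
$W=g\,\mathrm{Lie}(H)$, with $gH$ uniform in $\cF$. If $H$ is finite, let
$W=gW_0$, with $W_0$ a fixed line and $g$ uniform in the preimage of $\cF$ in
$G$. In both cases $0\ne W\ne\g$, and $W$ satisfies the hypothesis of
Lemma~\ref{split}.

For $b\in B$, the law of $b^{-1}W$ is within $m^4\eta$ of that of $W$. So
there is an absolute constant $C_1$ such that, if $\eta\le m^{-C_1}/A$, then
some value of $W$ satisfies
\[
\|bZb^{-1}\|_W\lesssim\Theta^{-A}\quad\text{for all }b\in B .
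\]
Let $X$ be in the Chevalley basis. By Lemma~\ref{component}, there is $\phi$
of moderate norm with $\phi(Y)=X$. By Lemma~\ref{burnside}(i),
$\ad X=\sum_bc_b\,bZb^{-1}$ with moderate $c_b$. Hence
$\|\ad X\|_W\lesssim\Theta^{-A}$.

By \eqref{leibniz} and Lemma~\ref{burnside}(ii), every $\phi$ of norm at most
$1$ now satisfies $\|\phi\|_W\lesssim\Theta^{-A}$. But some such $\phi$ has
$\|\phi\|_W=1$, because $0\ne W\ne\g$. This is a contradiction when $A$ is a
large enough power of $m$. Hence $\eta\ge m^{-O(1)}$.

(b) We follow the pattern of zero estimates on group varieties \cite{MaWu};
compare \cite{EMO}. Suppose that $P\ne0$ vanishes on $S^{mn}$. For
$0\le j\le m$, let
\[
X_j=\{g\in G:P(sg)=0\text{ for all }s\in S^{jn}\}.
\]
These varieties decrease, contain $1$, and have dimension below $m$. So
$\dim X_j=\dim X_{j+1}$ for some $j<m$. Let $X$ be a component of $X_{j+1}$
of this dimension. Then $sX$ is a component of $X_j$ for each $s\in S^n$.

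The group $G$ is open and closed in the variety of Lie algebra endomorphisms
of $\g$, which is defined by quadrics in $m^2$ variables. So, by B\'ezout's
theorem, $X_j$ has at most $D^{m^2}$ components. The stabilizer $H$ of $X$
under left translation is a proper closed subgroup, and (a) gives
\[
(1+m^{-O(1)})^n\le|S^nH/H|\le D^{m^2}.
\]
Hence $n\le m^{O(1)}\log D$.
\end{proof}

\section{Cartan decomposition and free pairs}\label{sec:cartan}

\subsection{The bound}

\begin{theorem}\label{free}
If $S\subset G(\Qb)$ is dense and $e(S)\ge1$, then $S^N$ contains a free pair
for some $N\le m^{O(1)}$.
\end{theorem}

We will play ping-pong in a module whose dimension may be exponential in $m$,
so the spanning principle is too costly there. The next lemma replaces it.
Its proof is an instance of the determinant method \cite{BP}: the determinant
is huge, but we only use its size per row.

\subsection{Choosing conjugators}

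\begin{lemma}\label{norming}
Let $D=8m$. There are an adapted place $v$ and a set $B\subset S^{m^{O(1)}}$
such that $\|P\|\lesssim\max_{b\in B}|P(b)|$ for all $P\in\cP_D$ with
coefficients in $k$.
\end{lemma}

\begin{proof}
Since $\dim\cP_j\le(j+1)^{m^2}$, there is a positive multiple
$D'\le m^{O(1)}$ of $D$ such that $M=\dim\cP_{D'}$ and $M'=\dim\cP_{D'-D}$
satisfy $M'\ge M/2$. Note that $\log M\le m^{O(1)}$.

Let $Q_1,\ldots,Q_M$ be monomials that form a basis of $\cP_{D'}$. By
Theorem~\ref{escape}(b), there is a set
$B=\{b_1,\ldots,b_M\}\subset S^{m^{O(1)}}$ with
$\Delta=\det(Q_i(b_j))\ne0$. Conjugation by $G$ acts on $\cP_{D'}$ with
determinant $1$, so $\Delta$ is unchanged when $S$ is conjugated. Expanding
the determinant gives
$\theta_v:=M^{-1}\log|\Delta|_v\le m^{O(1)}(\iota_v+e_v)$ at every place.
Choose $v$ adapted to $\theta$, so that $|\Delta|^{1/M}\gtrsim1$.

Let $\|P\|=1$ and $\delta=\max_B|P|$; we may assume that $\delta\le1$. Choose
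a basis $\Phi_1,\ldots,\Phi_M$ of $\cP_{D'}$ whose first $M'$ members span
$P\cdot\cP_{D'-D}$. If $k=\C$, take it orthonormal in $L^2(\cK)$; translation
invariance of $\cP_{D'}$ then gives $\|\Phi_i\|\le\sqrt M$. Otherwise, take
it to be an $\cO_k$-basis of the unit ball. In both cases the determinant of
$(Q_i)$ in this basis has modulus at most $\prod_i\|Q_i\|$, and each
$\|Q_i\|$ is moderate.

By Lemma~\ref{poly}, $|\Phi_i(b)|\lesssim1$ for all $i$ and all $b\in B$. For
$i\le M'$ we have $\Phi_i=PQ$, and the same lemma gives $\|Q\|\lesssim1$, so
$|\Phi_i(b)|\lesssim\delta$. Therefore
\[
1\lesssim|\Delta|^{1/M}\lesssim|\det(\Phi_i(b_j))|^{1/M}
\lesssim\delta^{M'/M}\le\delta^{1/2}. \qedhere
\]
\end{proof}

Fix this $v$ and $B$. Let $\alpha$ be a simple root, and let $\mathfrak u$ be
the sum of the root spaces of the positive roots that involve $\alpha$. Put
$i=\dim\mathfrak u$, and let $u_0\in\Lambda^i\mathfrak u$ be a unit vector.
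It generates an irreducible module $E\le\Lambda^i\g_k$, which inherits a
$\cK$-invariant norm with orthogonal weight spaces. The highest weight
$\lambda$ of $E$ is a multiple of the fundamental weight of $\alpha$. So each
other weight is $\lambda-\alpha$ minus a sum of positive roots.

Let $f_0$ be the linear form with $f_0(u_0)=1$ that kills the other weight
spaces. If $g=\kappa_1t\kappa_2$ is a Cartan decomposition, then on $E$
\begin{equation}\label{kak}
g=\lambda(t)(\kappa_1u_0\otimes f_0\kappa_2+r),\qquad
\|r\|\le|\alpha(t)|^{-1},\qquad
|\alpha(t)|\le|\lambda(t)|=\|g\|_E\le\|g\|^m .
\end{equation}
Call a unit vector \emph{extreme} if it is proportional to a vector in
$G(k)u_0$, and define extreme linear forms in the same way from $f_0$. By the
Iwasawa decomposition, these lie in $\cK u_0$ and $f_0\cK$ up to scalars of
modulus $1$.

\begin{lemma}\label{separate}
Given at most eight functions $P_j(g)=f_j(g^{\pm1}u_j)$, with $u_j$ and $f_j$
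extreme, there is $b\in B$ such that $|P_j(b)|\gtrsim1$ for all $j$.
\end{lemma}

\begin{proof}
Each $P_j$ lies in $\cP_m$ and has norm $1$. By Lemma~\ref{poly}, their
product has norm $\gtrsim1$. By Lemma~\ref{norming}, it has modulus
$\gtrsim1$ at some $b\in B$. Each factor is moderate at $b$.
\end{proof}

\subsection{The proof of Theorem \ref{free}}

\begin{proof}
The words we use are those of Tits \cite{Tits} and of Breuillard and Gelander
\cite{BG}. Below, no implied constant depends on $n$.

By Lemma~\ref{diffuse}, there is $g=\kappa_1t\kappa_2\in S^n$ with
$\|g\|\ge\Theta^{\sqrt{n/m}/2}$. Roots have height at most $m$, so some
simple root $\alpha$ satisfies
\[
\eps_0:=|\alpha(t)|^{-1}\le\Theta^{-\sqrt{n/m^3}/2}.
\]
Let $E$ be the corresponding module. Say that an element of $G(k)$ has
\emph{type} $(u,f)$ if it acts on $E$ as $c(u\otimes f+r)$, with $u$ and $f$
extreme, $\|r\|\lesssim\eps_0$ and $|c|\gtrsim1/\eps_0$. If $b,b'$ have
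moderate norm and $h$ has type $(u,f)$, then $bhb'$ has type $(bu,fb')$,
after normalizing these to unit length. By \eqref{kak}, $g$ has type $(u,f)$
with $u=\kappa_1u_0$ and $f=f_0\kappa_2$.

The Cartan decomposition of $g^{-1}$ gives a unit vector $w$ such that
$g^{-1}w$ has norm $\|g^{-1}\|_E\ge1$ and is proportional to an extreme
vector $w'$. By Lemma~\ref{separate}, choose $b_1\in B$ with
$|f(b_1^{\pm1}w')|\gtrsim1$ for both signs, and put $h=gb_1g^{-1}$. Then
\[
h^{\pm1}=\lambda(t)\bigl(u\otimes fb_1^{\pm1}g^{-1}+rb_1^{\pm1}g^{-1}\bigr).
\]
The form $fb_1^{\pm1}g^{-1}$ has norm $\gtrsim\|g^{-1}\|_E$, as we see by
evaluating it at $w$. The second term has norm $\lesssim\eps_0\|g^{-1}\|_E$.
So $h^{\pm1}$ has type $(u,f_\pm)$ for some extreme forms $f_\pm$.

Next choose $b_2\in B$ with $|f_+(b_2u)|\gtrsim1$ and
$|f_-(b_2^{-1}u)|\gtrsim1$, and put $x=hb_2$. Each $a\in\{x,x^{-1}\}$ then
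has a type $(u_a,f_a)$ with $|f_a(u_a)|\gtrsim1$.

Finally choose $b_3\in B$ such that the eight numbers
$f_a(b_3^{\pm1}u_{a'})$, with $a,a'\in\{x,x^{-1}\}$, have modulus
$\gtrsim1$. Put $y=b_3xb_3^{-1}$. All four letters now have types, and
$|f_a(u_{a'})|\gtrsim1$ whenever $a'\ne a^{-1}$.

When $n$ is a large enough power of $m$, the number $\eps_0$ is small enough
for Lemma~\ref{pingpong} to apply. The lengths of $x$ and $y$ are at most
$2n+m^{O(1)}$.
\end{proof}

\section{Linear groups in characteristic zero}

We return to an arbitrary $S\subset\GL(d,F)$.

\begin{proof}[Proof of Theorem~\ref{main}]
We begin with (c). Let $\g$ be a simple ideal of $\s$. By Levi's theorem,
$\g$ has a non-trivial irreducible module $V$ of dimension at most $d$. Let
$\tilde G\le\SL(V)$ be the connected group with Lie algebra $\g$, and apply
Theorem~\ref{schur} to the preimage of $S_{\g,1}$ in $\tilde G$. Every weight
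of $V$ has a multiple in the root lattice, so the element obtained is
non-cyclotomic. It comes from a word of length at most $12d\cdot2^{8d+6}$ in
$S$.

For (a), choose $\g$ as in \eqref{reduce}, and specialize $S_{\g,\tau(S)}$ by
Lemma~\ref{special}. By Theorem~\ref{gap} and Lemma~\ref{diffuse}, a power
$S'$ of this set, with exponent $m^{O(1)}$, satisfies $e(S')\ge1$. Apply
Theorem~\ref{free} and lift the free pair. Since $m\le d^2$, this proves (a).

For (b), no specialization is needed, and $\hat h(S')\ge m^{-O(1)}$ by
Lemma~\ref{hhat}. The set $S'$ comes from words of length at most
$L=d^{O(1)}\tau(S)$, acting by conjugation on a subquotient of $M(d,\Qb)$.
Hence $R_v(S')\le R_v(S)^{2L}$ at every place, and
$\hat h(S)\ge\hat h(S')/(2L)$.
\end{proof}

We also need the following case of \cite[Theorem 7]{BreJ}. If $S$ is a finite
set of $n\times n$ matrices over an algebraically closed, complete,
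non-archimedean field, then
\begin{equation}\label{ultra}
\lim_j\|S^j\|^{1/j}
=\max\{|\lambda|^{1/j}:j\le n^2,\ \lambda\text{ an eigenvalue of some }
g\in S^j\}.
\end{equation}

\begin{proof}[Proof of Corollary~\ref{cor}]
(a) The identity component of the Zariski closure acts irreducibly, so $\s$
embeds in $M(d,\C)$, compatibly with conjugation by $\Gamma$, and generates
it as an algebra. If all eigenvalues of $g$ on $\s$ were roots of unity, then
so would be its eigenvalues on $M(d,\C)$. These are the ratios of the
eigenvalues of $g$. Hence $\tau(S)\le t$.

(b) Identify $\C$ with some $\C_p$ in such a way that the given eigenvalue
has modulus greater than $1$. Then \eqref{ultra}, applied on $\s$, gives
$\tau(S)\le d^4$. An unbounded Zariski-dense subgroup of $\SL(d)$ over a
$p$-adic field has an element with two eigenvalues of different moduli
\cite[Theorem 6.1]{BEHHO}, so it satisfies the hypothesis.
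\end{proof}

\section{Comments on polynomial bounds}\label{sec:comments}

We use a theorem of Guralnick \cite[Theorem B]{Gur} in the following weak
form. Let $q>2m+13$ be prime. If a finite subgroup of
$\GL(m,\overline{\F}_q)$ is generated by $q$-elements and has no non-trivial
normal $q$-subgroup, then it is a central product of quasisimple groups of
Lie type in characteristic $q$.

\begin{proof}[Proof of Theorem~\ref{babai}]
By Theorem~\ref{main}, a polynomial bound for $\tau(S)$ gives polynomial
bounds for $N(d)$ and for the height gap. To bound $\tau(S)$, it suffices by
Section~\ref{sec:prelim} and Theorem~\ref{schur} to treat a dense
$S\subset G(\Qb)$. By Lemmas~\ref{diffuse} and~\ref{burnside}(iv), we then
need only show that $e(S^L)\ge m^{-O(1)}$ for some $L=m^{O(1)}$. This holds
if Breuillard's question has a positive answer, because $e(S)\ge\hat h(S)$.

Now assume Babai's conjecture for groups of Lie type, and let $L\ge2m^2$ be a
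large power of $m$. By Theorem~\ref{gap}, we may assume that $g^{M_0}$ is
unipotent for all $g\in S^L$. We derive a contradiction.

By Linnik's theorem, there is a prime $q\equiv1\pmod{3M_0}$ with
$\log q\le m^{O(1)}$; it does not depend on $L$. By \eqref{ultra}, all traces
of $\Gamma=\langle S\rangle$ are integral at a place above $q$. Since
$\Gamma$ spans $\End(\g)$, it preserves a lattice there. Let
$\bar\Gamma\le\GL(m,\overline{\F}_q)$ be the semisimplification of its
reduction. Apply the spanning principle to this representation together with
its Frobenius twist: the traces lie in $\F_q$ on $S^L$, and hence on
$\Gamma$. As $q>m$, the group $\bar\Gamma$ can be realized over $\F_q$. So
$\log|\bar\Gamma|\le m^{O(1)}$.

Suppose that $q\nmid|\bar\Gamma|$. Then the representation of $\bar\Gamma$
lifts to characteristic $0$. Its character agrees with the trace of $\Gamma$
on $S^L$, since the eigenvalues there have order prime to $q$. By the
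spanning principle they agree on $\Gamma$. So the trace takes finitely many
values on $\Gamma$, which contradicts density.

Hence $q$ divides $|\bar\Gamma|$, and Guralnick's theorem applies to the
normal subgroup generated by the $q$-elements. Let $X$ be the simple quotient
of one of its factors. There are at most $\log_2|\bar\Gamma|$ factors, and
$|\mathrm{Out}(X)|\le(\log|X|)^{O(1)}$. So a subgroup of index $m^{O(1)}$ in
$\Gamma$ maps onto $X$, and it is generated by words of length $m^{O(1)}$. By
Babai's conjecture, every element of $X$ is the image of an element of $S^L$,
provided $L$ was chosen large enough. Thus $X$ has exponent dividing $qM_0$.
But $X$ contains $\SL(2,q)$ or $\mathrm{PSL}(2,q)$, and so has an element of
order $(q-1)/2>M_0$. This is a contradiction.
\end{proof}

The length of a free pair must grow at least linearly with $d$. In
$F_2\wr\Z/n\Z\le\GL(2n,\Z)$, let $t$ be the shift. Let $s$ have the two free
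generators of $F_2$ in positions $0$ and $\lfloor n/2\rfloor$, and the
identity elsewhere. Then $\langle s,t\rangle$ is not solvable-by-finite. The
conjugates $t^jst^{-j}$ and $t^{j'}st^{-j'}$ commute when
$|j-j'|<\lfloor n/2\rfloor$. So every word of length below
$\lfloor n/2\rfloor$ that is trivial in the metabelian group $\Z\wr\Z$ is
trivial in $\langle s,t\rangle$. Evaluating $[[x,y],[x^{-1},y]]$ shows that
no free pair $x,y$ has both lengths below $\lfloor n/2\rfloor/16$.

\end{document}
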